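\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\H{\mathcal H}
\def\S{\mathcal S}
\def\V{\mathcal V}
\def\p{\partial}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Op}{Op}
\newcommand{\pair}[1]{\left\langle #1 \right\rangle}

\title[Passive observations of cubic waves]{Detection of space-time and Hermitian connections from passive observations of cubic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cubic wave equation $\Box_\nabla\phi+q\phi+\kappa|\phi|^2\phi=0$ on a Hermitian bundle over an unknown globally hyperbolic space-time of dimension $1+3$. The initial data are random, with an unknown law from a class of smooth perturbations of Gaussian laws, and the observer has no sources. We prove that the correlation functions of $\phi$ on an arbitrarily small open set determine, in the whole causal past of that set, the conformal structure, the bundle, the connection, $q$, $\kappa$ and the law of $\phi$, up to the natural gauge. The field need not be small. The only geometric assumption is that no open family of light rays refocuses. For the linear equation the statement is false. The proof shows that the four-point function locates the collisions of the ambient waves, and that the five-point function measures the field at a collision point.
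\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about what an observer can learn from a non-linear wave by only watching it. Kurylev, Lassas and Uhlmann \cite{KLU} discovered that non-linear interaction can be used to determine a space-time from local measurements. Chen, Lassas, Oksanen and Paternain \cite{CLOP} then showed that the interaction of three cubic waves determines a Hermitian connection. In both works the observer sends out carefully designed waves and waits for an echo. The information obtained is therefore confined to the causal diamond, where a signal can go and come back.

An observer of an astrophysical field has no such sources, and almost everything that is visible lies outside the causal diamond. It is natural to ask whether the sources are needed. We show that they are not. The fluctuations already present in the field interact with each other, and the resulting correlations determine the geometry. As no outgoing signal is involved, the region that is recovered is the whole causal past of the observer.

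\subsection{Random cubic waves}

Let $M=[0,T]\times M_0$, where $M_0$ is a closed three-manifold, and let $g=-c\,dt^2+g_t$ be a smooth Lorentzian metric on $M$. We write $\Sigma=\{t=0\}$ and $M^\circ=\{0<t<T\}$, and denote by $\nu$ the future unit normal of $\Sigma$. A \emph{light ray} is an inextendible null geodesic, up to parametrization. We assume that there is no refocusing:
\begin{itemize}
\item[(NR)] if $y\ne y'$, then no non-empty open set of light rays through $y$ passes through $y'$.
\end{itemize}
This holds when light rays have no conjugate points, but it also allows caustics and multiple images. It fails on the round $[0,\pi]\times S^3$.

Let $E$ be a real vector bundle over $M$ with a fibre metric and a compatible connection $\nabla$. Hermitian bundles are a special case. We consider
\begin{equation}\label{eq}
P\phi+\kappa|\phi|^2\phi=0,\qquad P=\Box_\nabla+q,\quad \Box_\nabla=\nabla^*\nabla,
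\end{equation}
where $q$ is a smooth symmetric endomorphism and $\kappa>0$ is a smooth function. Let $\Lambda=(1+\Delta)^{1/2}$, where $\Delta\ge0$ is the connection Laplacian of $\Sigma$. We write the Cauchy data as
\[
u=(\Lambda\phi,\nabla_\nu\phi)|_\Sigma\in\H^k:=H^k(\Sigma;E\oplus E).
\]

The data are random. Let $\xi$ be white noise on $\Sigma$ with values in $E\oplus E$, and let $B$ be a real, invertible, elliptic, classical pseudodifferential operator of order $-s$. We assume that the principal symbol of $BB^*$ commutes with $J(u_0,u_1)=(u_1,-u_0)$. This says that waves leaving a point of $\Sigma$ in opposite directions are uncorrelated to leading order. Let $\mathbb G$ be the law of $B\xi$. We take the law of $u$ to be the probability measure
\begin{equation}\label{law}
\rho(u)\,d\mathbb G(u),
\end{equation}
where $\rho\ge0$ is smooth on $\H^{m_0}$, with bounded support and bounded derivatives. Here $m_0$ is an absolute constant, fixed in Lemma \ref{lem_beam}, and $s\ge 9m_0+32$.

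The basic example is $B=\Lambda^{-s}$ with $\rho$ a cutoff to a large ball. This is a truncated form of the Gaussian randomization in \cite{BT}. In general the spectrum may depend on position, direction and polarization, and $\rho$ allows the low frequencies to be far from Gaussian and to have any smooth mean.

We call $(M,g,E,\nabla,q,\kappa,B,\rho)$ a \emph{system}. Its solution $\phi$ is a bounded random section over $M$.

\subsection{Formulation of the inverse problem}

The observer knows the geometry of an open set $\mho\subset M^\circ$ and the correlation functions $\E[\phi(z_1)\otimes\dots\otimes\phi(z_m)]$ for $z_j\in\mho$. Equivalently, the observer knows the law of $\phi|_\mho$. Nothing else about the system is known. By the finite speed of propagation, the data contain no information on the coefficients at points of $M^\circ$ outside
\[
\mathbb P(\mho)=I^-(\mho)\cap\{t>0\},
\]
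where $I^-$ denotes the chronological past.

Apart from changes of coordinates and of frames there is a conformal gauge. If $g$ and $\phi$ are replaced by $\Omega^2g$ and $\Omega^{-1}\phi$, then \eqref{eq} keeps its form, with the same $\nabla$ and $\kappa$ and a new $q$.

\begin{definition}
Two systems \emph{agree} on open sets $O_j\subset M_j^\circ$, $j=1,2$, if there are a diffeomorphism $\Psi:O_1\to O_2$ preserving the time orientation, a smooth function $\Omega>0$ on $O_1$, and a bundle isometry $U$ covering $\Psi$, such that
\[
\Psi^*g_2=\Omega^2g_1,\qquad U^*\nabla_2=\nabla_1,
\]
and such that $\Omega\,U^{-1}(\phi_2\circ\Psi)$ has the same law as $\phi_1|_{O_1}$.
\end{definition}

\begin{theorem}\label{main}
Suppose that two systems agree on non-empty open sets $\mho_1$ and $\mho_2$. Then $(\Psi,\Omega,U)$ extends so that they agree on $\mathbb P(\mho_1)$ and $\mathbb P(\mho_2)$. With these identifications,
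\[
\kappa_1=\kappa_2,\qquad P_1=\Omega^3P_2\,\Omega^{-1}\qquad\text{on }\mathbb P(\mho_1).
\]
If the bundles and connections are Hermitian and $U$ is complex linear over $\mho_1$, then so is its extension.
\end{theorem}

The set $\mho$ can be arbitrarily small in both space and time. In the setting of \cite{CLOP}, with $\kappa>0$ and $M_0$ a large flat torus, the theorem recovers the connection up to gauge in the causal diamond and in all the rest of the past, without a source. It also covers points whose light passed the observer before the observation began.

\begin{remark}[The linear equation]
For $\kappa=0$ the theorem is false. Change $\nabla$ and $q$ arbitrarily on a compact set $K\subset M^\circ$ disjoint from the causal future of $\mho$. Let $R$ send data for the old equation to the data for the new one that give the same solution near $t=T$. The two solutions agree outside the causal past of $K$, hence on $\mho$. The two operators have the same bicharacteristics and coincide near $t=0$ and $t=T$. Therefore $R$ is an invertible classical pseudodifferential operator of order zero whose principal symbol commutes with $J$. Replacing $(B,\rho)$ by $(RB,\rho\circ R^{-1})$ gives the same law on $\mho$.
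\end{remark}

Let us describe the proof. The observer correlates $\phi$ with wave packets of frequency $\lambda$ that point along light rays. The four-point function of such measurements has size $\lambda^{-6s-5}$ when the four rays come from a common point and their momenta there sum to zero. It is smaller when the rays have no common point. This determines the conformal structure of the region visible from $\mho$, and the polarization of the same term determines the connection.

For five rays from a common point $y$, the leading term is proportional to the random value $\phi(y)$. Five rays thus act as a virtual detector at $y$, and they determine the law of $\phi$ in the visible region. This region can now replace $\mho$, and the whole past is visible from it.

The amplitude is fixed, so we cannot linearize in a small parameter. We condition instead on the frequencies below $\lambda^{9/10}$, treat them exactly, and expand in the remaining ones.

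\subsection{Comparison with previous literature}

The method of \cite{KLU,CLOP} has been extended to the Einstein equations \cite{KLOU}, to the Yang--Mills and Yang--Mills--Higgs equations \cite{YM,YMH}, and to the Standard Model \cite{SM}. On curved space-times it recovers potentials, connections and general non-linearities \cite{FO,OZ,CLZ}. It also applies to disjoint sources and receivers \cite{FLO} and to scattering data \cite{AILT}. All these results use a family of sources or incoming waves chosen by the observer. We are not aware of an earlier uniqueness theorem for this class of problems that uses neither.

There are two kinds of passive results. In \cite{KLU} the conformal structure of a region is recovered when each of its points emits light and the signals can be told apart. Here nothing is emitted after the initial time. In passive imaging \cite{CdV,GP,HLOS}, two-point correlations of a linear wave give information on a time-independent medium. The remark above shows that this cannot work for time-dependent media outside the future of the observer.

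Several ideas in the proof have a history. The leading term of our four-point function is a variable coefficient form of the collision term of wave turbulence \cite{Has}. That singularities of correlation functions mark interaction points is known in physics \cite{MSZ}, and Engelhardt and Horowitz \cite{EH} proposed using this to reconstruct a conformal metric in holography. Green and Porto \cite{GrP} observed that classical fluctuations produce such resonant singularities in cosmological correlators. Refocusing, and the description of points by their skies, are studied in \cite{Low}. Our use of Gaussian beams follows \cite{FO,FLO}, and the gauge in Section \ref{sec_conn} is built from parallel transports as in \cite{CLOP}.

\subsection{Questions left open}

The data in Theorem \ref{main} are a law, which is determined by an infinite sequence of independent observations. We make no claim about a single realization. The quasi-invariance of smooth Gaussian measures under the cubic flow \cite{GOTW} suggests that one is not enough. We do not know whether (NR) can be removed, nor whether one can take $\rho=1$. We expect that the theorem has analogues for the Yang--Mills--Higgs and Einstein equations, but we do not prove them.

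\subsection{Outline of the paper}

Section \ref{sec_prelim} treats the direct problem and waves in a slowly varying potential. Section \ref{sec_corr} computes the high frequency limits of the correlations. Section \ref{sec_inv} recovers the system from these limits and proves Theorem \ref{main}.

\section{Preliminaries}\label{sec_prelim}

\subsection{Direct problem}

We extend the coefficients to $-1\le t\le T+1$. As $\kappa>0$, the energy of a solution grows at most exponentially. The embedding $H^1\subset L^6$ and Gr\"onwall's inequality then bound the $H^2$ norm, and Moser's inequality bounds the higher norms. Thus \eqref{eq} is globally solvable, and
\begin{equation}\label{tame}
\|\phi\|_{C^k}\le C_{k,R}(1+\|u\|_{\H^{k+1}})\qquad\text{if }\|u\|_{\H^1}\le R.
\end{equation}
The map $u\mapsto\phi$ is smooth from $\H^{m_0}$ to $C(M;E)$, with derivatives bounded on bounded sets.

A \emph{weight} is a smooth function $H:\H^{m_0}\to\C$ which, together with each of its derivatives, is bounded on bounded sets. Polynomials in values of $\phi$, or in integrals of $\phi$ against test sections, are weights.

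All multilinear forms, including the fibre metric, are extended complex multilinearly. We write $Q(\phi)=\kappa|\phi|^2\phi$ and
\[
\tau(a,b,c,d)=\pair{a,b}\pair{c,d}+\pair{a,c}\pair{b,d}+\pair{a,d}\pair{b,c}.
\]
The derivatives of $Q$ at $\phi$ satisfy
\begin{equation}\label{Qder}
\pair{Q''(a,b),c}=2\kappa\,\tau(\phi,a,b,c),\qquad \pair{Q'''(a,b,c),d}=2\kappa\,\tau(a,b,c,d).
\end{equation}

\subsection{Notations for microlocal analysis}

We consider families that are polynomially bounded in a large parameter $\lambda$. A family is \emph{negligible} if it is $O(\lambda^{-\infty})$ in every $C^k$. We denote by $\WF$ the semiclassical wave front set with parameter $1/\lambda$, a subset of the radially compactified cotangent bundle \cite[Appendix E]{DZ}. If two families have compact wave front sets, that of their product lies in the fibrewise sum. The integral of a compactly supported family is $O(\lambda^{-\infty})$ if its wave front set misses the zero section.

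Set $\mu=\lambda^{9/10}$. A family $V$ is \emph{slow} if it is bounded in $C^{m_0-1}$ and $\|V\|_{C^k}\le C_k\mu^k$ for all $k$. Let $V$ be a slow symmetric endomorphism, and put $L=P+V$. We write $G$ and $G^*$ for the solution operators of $L$ with zero Cauchy data at $t=0$ and at $t=T$, respectively. By the energy estimates, they preserve polynomial bounds and negligibility. All estimates below are uniform in $V$, given the constants in the definition of a slow family.

\begin{lemma}\label{lem_wf}
Multiplication by a slow family does not enlarge wave front sets. Moreover:
\begin{itemize}
\item[(a)] Let $Lw=F$, where $w$ vanishes near one end of the time interval, $F$ is compactly supported, and $\WF(F)$ misses the zero section. Then $\WF(w)$ lies in the union of $\WF(F)$ and the null bicharacteristics issued from $\WF(F)$ towards the other end.
\item[(b)] Let $F$ be compactly supported in $M^\circ$, and let $\WF(F)$ be a compact set of covectors $\zeta$ with $\pair{\zeta,\zeta}\ne0$. Then, up to negligible terms, $GF$ and $G^*F$ equal the same family $w$, compactly supported in $M^\circ$. It satisfies $\WF(w)\subset\WF(F)$ and
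\[
\|w-\lambda^{-2}\Op(\pair{\zeta,\zeta}^{-1})F\|_{L^2}\le C\lambda^{-3}\|F\|_{L^2}+O(\lambda^{-\infty}),
\]
where the symbol is cut off to a neighbourhood of $\WF(F)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A$ and $A'$ be semiclassical operators with disjoint microsupports. Integration by parts shows that $AVA'$ is negligible, since each step gains $\mu/\lambda$. Also $V$ is uniformly bounded on the semiclassical Sobolev spaces. Hence multiplication by $V$ preserves any bound $O(\lambda^{-k})$ that holds microlocally on an open set.

For (a), write $Pw=F-Vw$. We use the elliptic and propagation estimates \cite[Theorems E.33 and E.47]{DZ}, which apply since the principal symbol is scalar. The first bounds $w$ microlocally by $\lambda^{-2}Pw$ at a non-null covector. The second bounds $w$ at a non-zero null covector by $w$ at another point of the bicharacteristic, plus $\lambda^{-1}Pw$ along the segment between them. Outside the zero section and the set in (a), these estimates improve any bound $w=O(\lambda^{-k})$ to $O(\lambda^{-k-1})$. This proves (a) away from the zero section.

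The same argument shows that a source microsupported in $|\zeta|\le\epsilon$ produces a solution microsupported in $|\zeta|\le C\epsilon$. As $L$ is symmetric, the pairing of $w$ with such a source is the pairing of $F$ with such a solution. It is $O(\lambda^{-\infty})$ for small $\epsilon$. Hence $\WF(w)$ misses the zero section.

For (b), let $R$ be a microlocal parametrix of $P$ near $\WF(F)$, with kernel compactly supported in $M^\circ\times M^\circ$. Its norm on $L^2$ is $O(\lambda^{-2})$. Take $w\sim\sum_{j\ge0}(-RV)^jRF$. Then $Lw-F$ is negligible, and the claim follows from the energy estimates.
\end{proof}

\subsection{Gaussian beams and detectors}

Let $k$ be a non-zero null covector at $z\in M^\circ$, let $\gamma$ be its light ray, and let $e\in E_z\otimes\C$. We extend $k$ along $\gamma$ by the Hamilton flow, and $e$ by parallel transport. We denote by $d_\gamma$ the distance to $\gamma$ in an auxiliary Riemannian metric.

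A Gaussian beam phase is a complex function $\Phi$ near $\gamma$ such that $\Phi=0$ and $d\Phi=k$ on $\gamma$, $\operatorname{Im}\Phi\ge c\,d_\gamma^2$, and $\pair{d\Phi,d\Phi}$ vanishes to high order on $\gamma$. Let $a$ be supported near $\gamma$, with $a(z)=1$ and
\[
2\pair{d\Phi,da}+(\operatorname{div}\operatorname{grad}\Phi)\,a=0\qquad\text{on }\gamma.
\]
The Taylor coefficients of $\Phi$ on $\gamma$, and $a|_\gamma$, solve ordinary differential equations along $\gamma$. They are determined by their values at $z$ and they continue through conjugate points, with $a\ne0$; see \cite{Ral,KKL}. We write $\beta=ae^{i\lambda\Phi}$.

Let $\chi$ decrease along $\gamma$ from $1$ to $0$ on a short segment ending at $z$. A \emph{detector} and its \emph{reading} are
\[
f=-2i\lambda\pair{d\Phi,d\chi}\beta e,\qquad X=\int_M\pair{\phi,f}\,dV_g.
\]
The section $f$ can be supported in any neighbourhood of $z$, and its construction only uses $g$ and $\nabla$ there.

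Let $x\in\Sigma$ be the initial point of $\gamma$. At $x$, put $\eta=k|_{T\Sigma}$ and $\omega=k(\nu)=\pm|\eta|$. The \emph{mirror ray} $\gamma^\flat$ is the light ray of the null covector at $x$ with the same $\eta$ and the opposite $\omega$.

The principal symbol of $BB^*$ at $(x,\eta)$ preserves the eigenspace $\{(b,i\sgn\omega\,b)\}$ of $J$. It acts on $b$ by a positive Hermitian matrix. We divide this matrix by $\omega$ and call the result $n(k)$. We extend $n$ along the bicharacteristic by parallel transport. In this way $n(k)$ is defined for every non-zero null covector on $M$. It is smooth, Hermitian, definite, and positively homogeneous of degree $-2s-1$.

\begin{lemma}\label{lem_beam}
Let $\psi=G^*f$ and $p=(-\Lambda^{-1}\nabla_\nu\psi,\psi)|_\Sigma$. Let $v$ solve $Lv=0$ with the data $\lambda^{2s+1}BB^*p$. Then:
\begin{itemize}
\item[(a)] $\WF(\psi)$ lies in the bicharacteristic of $k$, and $\WF(p)\subset\{(x,\eta)\}$. Over $t>0$, $\WF(v)$ lies in the union of that bicharacteristic and the one over $\gamma^\flat$.
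\item[(b)] If $m_0$ is a large enough absolute constant, then on $M$
\begin{align*}
|\psi-\chi\beta e|&\le C\lambda^{-1/2}\exp(-c\lambda d_\gamma^2)+C\lambda^{-10},\\
|v+i\beta\,n(k)e|&\le C\lambda^{-1/2}\big(\exp(-c\lambda d_\gamma^2)+\exp(-c\lambda d_{\gamma^\flat}^2)\big)+C\lambda^{-10}.
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply Lemma \ref{lem_wf}(a) to $\psi$, and to the product of $v$ with the indicator function of $t>0$. In the second case the source is supported on $\Sigma$, and its only null singular covectors are the two over $(x,\eta)$.

For (b), we use Gaussian beams of a fixed finite order, with amplitudes that are polynomials in the variables transversal to the ray. Their construction and their error estimates involve a fixed number of derivatives of $V$, and this determines $m_0$. The leading transport equation does not contain $V$, and for $\psi$ its solution is $\chi ae$ on $\gamma$. This gives the first bound. It also shows that $p$ is a Gaussian wave packet with a polynomial amplitude, plus an error $O(\lambda^{-20})$ in $C^3$.

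Both the packet and the error have wave front set in $\{(x,\eta)\}$. Thus $\lambda^{2s}BB^*$ is bounded on the error, whatever the value of $s$. It maps the packet to another one, multiplying the leading amplitude by the principal symbol.

To leading order, $p=(-i\sgn\omega,1)\beta e$, whereas a beam $\beta b$ has the data
\[
(\lambda|\omega|,i\lambda\omega)\beta b=i\lambda\omega\,(-i\sgn\omega,1)\beta b.
\]
Hence the data of $v$ are, to leading order, those of $-i\beta\,n(k)e$. We match the lower order terms by beams along $\gamma$ and $\gamma^\flat$. The leading amplitude of the second beam vanishes on $\gamma^\flat$, and the second bound follows.
\end{proof}

\section{Microlocal analysis of the correlations}\label{sec_corr}

Consider $m$ detectors, with covectors $k_j$, polarizations $e_j$, rays $\gamma_j$ and readings $X_j$. We say that they \emph{collide} at $y\in M^\circ$ if the following conditions hold:
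\begin{itemize}
\item each ray passes through $y$ before it reaches the support of its detector;
\item no two of the rays have another common point;
\item $k_1+\dots+k_m=0$ at $y$.
\end{itemize}
In this case we write $n_j=n(k_j)$ at $y$, and define an operator on $m$-linear forms on $E_y\otimes\C$ by
\[
(\mathcal C\alpha)(a_1,\dots,a_m)=\sum_{j=1}^m\alpha(a_1,\dots,n_j^{-1}a_j,\dots,a_m).
\]
For $m=5$ and $b\in E_y\otimes\C$ we set
\begin{equation}\label{alpha}
\alpha_b(a_1,\dots,a_5)=\sum_{i<j}\frac{\pair{\tau(b,a_i,a_j,\cdot),\tau(a_{i'},a_{j'},a_{l'},\cdot)}}{\pair{k_i,k_j}},
\end{equation}
where $i',j',l'$ are the three indices other than $i,j$.

\begin{proposition}\label{prop_corr}
The following limits hold as $\lambda\to\infty$.
\begin{itemize}
\item[(a)] If two detectors differ only in their polarizations $e$ and $e'$, then
\[
\lambda^{2s+3/2}\,\E[X\overline{X'}]\to c\,\langle n(k)e,\overline{e'}\rangle.
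\]
\item[(b)] If four rays start from distinct points of $\Sigma$ and no point lies on all four, then $\lambda^{6s+5}\,\E[X_1X_2X_3X_4]\to0$.
\item[(c)] If four detectors collide at $y$, then
\[
\lambda^{6s+5}\,\E[X_1X_2X_3X_4]\to c\,\kappa(y)\,(\mathcal C\tau)(n_1e_1,\dots,n_4e_4).
\]
\item[(d)] If five detectors collide at $y$, and $\gamma_i^\flat\cap\gamma_j=\emptyset$ for $i\ne j$, then for every weight $H$
\[
\lambda^{8s+8}\,\E[HX_1\cdots X_5]\to c\,\kappa(y)^2\,(\mathcal C\alpha_b)(n_1e_1,\dots,n_5e_5),\qquad b=\E[H\phi(y)].
\]
\end{itemize}
The constants $c$ are non-zero and independent of the polarizations. In (a), $c$ depends only on the detector and the metric near it. In (c) and (d), it depends only on the detectors and the metric near the segments joining them to $y$.
\end{proposition}

The rest of this section is the proof. We treat $m=2,4,5$ together. We put $H=1$ in (a)--(c), and $X_2=\overline{X'}$ in (a).

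\subsection{Conditioning on the low frequencies}

Let $\Pi$ be the spectral projection of $\Lambda$ onto $[1,\mu]$. Write
\[
u=u'+u'',\qquad u'=B\Pi\xi,\quad u''=B(1-\Pi)\xi.
\]
Under $\mathbb G$ these are independent. By Weyl's law, the $r$th moment of $\|u''\|_{\H^{m_0}}$ is $O(\mu^{r(m_0+2-s)})$.

We have to integrate $\rho HX_1\cdots X_m$ with respect to $\mathbb G$. As $\rho$ has bounded support, each derivative of this function is $O(\lambda^m)$ uniformly on $\H^{m_0}$. We expand it in $u''$ about $u'$. The terms of odd degree have mean zero. The remainder of degree $2m$ contributes
\[
O\big(\lambda^m\mu^{2m(m_0+2-s)}\big).
\]
As $s\ge9m_0+32$, this is $o(\lambda^{-2s-3/2})$, $o(\lambda^{-6s-5})$ and $o(\lambda^{-8s-8})$ for $m=2,4,5$, respectively. It remains to consider the terms of degree at most $2m-2$.

These terms vanish unless $u'\in\supp\rho$, so we fix such a $u'$. It is bounded in $\H^{m_0}$. As $B$ is elliptic and invertible, $\|u'\|_{\H^k}\le C_k\mu^{k-m_0}$ for $k\ge m_0$. Let $\phi'$ be the solution with the data $u'$. By \eqref{tame}, both $\phi'$ and $V=Q'(\phi')$ are slow, uniformly in $u'$. We apply Section \ref{sec_prelim} with this $V$, and take all derivatives of $Q$ and $X_j$ at $\phi'$ and $u'$. Since $\phi'$ is slow, $X_j(u')=O(\lambda^{-\infty})$. Thus we may assume that each factor $X_j$ enters with degree at least one.

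Let $\psi_j$, $p_j$ and $v_j$ be as in Lemma \ref{lem_beam}. Green's formula gives $DX_j[u]=\int_\Sigma\pair{p_j,u}$. Hence the covariance of $u''$ with $DX_j[u'']$ is $B(1-\Pi)B^*p_j$. The family $\Pi B^*p_j$ is negligible, as $\WF(p_j)$ misses the zero section and $\mu/\lambda=\lambda^{-1/10}$. We may therefore replace this covariance by
\[
h_j=BB^*p_j.
\]
The linearized solution with the data $h_j$ is $\lambda^{-2s-1}v_j$.

For $m=2$ the only remaining term is $\lambda^{-2s-1}\int\langle v,\overline{f'}\rangle\,dV_g$. By Lemma \ref{lem_beam}(b) it equals
\[
2\lambda^{-2s}\int|\beta|^2\langle d\overline\Phi,d\chi\rangle\,\langle n(k)e,\overline{e'}\rangle\,dV_g+O(\lambda^{-2s-2}).
\]
On $\gamma$ the function $\pair{k,d\chi}$ has one sign and is not identically zero. Integrating the Gaussian in the three transversal variables, and then averaging over $u'$, proves (a).

\subsection{Interactions of two waves}

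Now let $m=4$ or $5$. In each of (b)--(d), the rays start from distinct points of $\Sigma$. So for $i\ne j$, each of $\gamma_i,\gamma_i^\flat$ is distinct from each of $\gamma_j,\gamma_j^\flat$. Two such rays meet at finitely many points, none on $\Sigma$, and they have different directions there.

By a \emph{pair} we mean $Q''(v_i,v_j)$ or $Q''(\psi_i,v_j)$ with $i\ne j$. We cut pairs off near $t=T$, where all the $\psi_l$ vanish. A pair is negligible near $\Sigma$, by Lemma \ref{lem_beam}(a) and the finite speed of propagation. Its norm in $L^2$ is $O(\lambda^{-1})$, by Lemma \ref{lem_beam}(b). The sum of two non-parallel null covectors is not null, so Lemma \ref{lem_wf}(b) applies. Thus, for a pair $F$,
\begin{equation}\label{pairs}
GF=G^*F=w\ \text{ up to negligible terms},\qquad \|w\|_{L^2}=O(\lambda^{-3}),
\end{equation}
where $w$ is compactly supported in $M^\circ$ and $\WF(w)\subset\WF(F)$.

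The higher derivatives of $X_l$ are obtained by differentiating \eqref{eq}. Let $I$ be a set of at least two indices, with $l\notin I$. Put
\begin{equation}\label{rec}
F_I=\sum Q^{(r)}(v_{I_1},\dots,v_{I_r}),\qquad v_I=-GF_I,
\end{equation}
where the sum is over the partitions of $I$ into $r=2$ or $3$ blocks, and $v_{\{j\}}=v_j$. Then
\begin{equation}\label{der}
D^{|I|}X_l[h_j:j\in I]=-\lambda^{-(2s+1)|I|}\int_M\pair{\psi_l,F_I}\,dV_g.
\end{equation}

\begin{lemma}\label{lem_neg}
For distinct indices, the following are $O(\lambda^{-\infty})$:
\begin{itemize}
\item[(i)] $DX_l[h_i]$;
\item[(ii)] the norm of the functional $D^2X_l[h_i,\cdot\,]$ on $\H^{m_0}$;
\item[(iii)] in case (d), $D^3X_l[h_i,h_j,h_r]$.
\end{itemize}
\end{lemma}

\begin{proof}
The families $p_l$ and $h_i$ are concentrated at different points of $\Sigma$, and this gives (i).

Let $v$ solve $Lv=0$ with arbitrary data $u$. By the symmetry in \eqref{Qder},
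\[
D^2X_l[h_i,u]=-\lambda^{-2s-1}\int_M\pair{Q''(\psi_l,v_i),v}\,dV_g.
\]
Up to a negligible term the pair equals $Lw$, with $w$ compactly supported in $M^\circ$. Integration by parts gives (ii).

In case (d), the product of $\psi_l$ and $v_i$ is negligible away from $y$, and no mirror ray passes through $y$. By \eqref{pairs} and \eqref{rec}, the wave front set of each integrand in (iii) contains at most the covector $k_l+k_i+k_j+k_r$ at $y$. This is minus the fifth covector, so it is non-zero.
\end{proof}

\subsection{The surviving Wick pairings}

Consider a term of the expansion in which $X_j$ has degree $d_j\ge1$ and $\rho H$ has degree $d_0\ge0$. Then
\begin{equation}\label{excess}
d_0+\sum_{j=1}^m(d_j-1)\le m-2.
\end{equation}
By Wick's theorem, its mean over $u''$ is a sum over the pairings of all the arguments. All forms involved are polynomially bounded in $\lambda$, so a pairing that contains an expression from Lemma \ref{lem_neg} is negligible. By (i) and (ii), each factor $X_i$ of degree one must be paired with $\rho H$ or with a factor $X_l$ of degree at least three.

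Suppose that no $X_l$ has degree three or more, and let $\ell$ be the number of factors of degree one. Then \eqref{excess} gives $d_0\le\ell-2$, so no pairing survives.

Suppose next that $m=5$ and that some $X_l$ has degree exactly three. By \eqref{excess}, either there are four factors of degree one and $d_0\le1$, or there are three, one factor of degree two, and $d_0=0$. In both cases three factors of degree one must be paired with $X_l$. The pairing is negligible by (iii).

We are left with $d_l=m-1$ for one $l$, with all the other factors of degree one and paired with $X_l$, and with $d_0=0$. Up to $O(\lambda^{-\infty})$, the mean over $u''$ of the Taylor polynomial is therefore
\begin{equation}\label{survive}
\rho(u')H(u')\sum_{l=1}^mD^{m-1}X_l[h_j:j\ne l].
\end{equation}

\subsection{Interactions of four and five waves}

Let $m=4$. Each term of \eqref{der} that contains $G$ is the integral of a pair against some $w$ as in \eqref{pairs}. Such an integral is $O(\lambda^{-4})$. Hence, if $i,j,r$ are the indices other than $l$,
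\[
\lambda^{6s+3}D^3X_l[h_i,h_j,h_r]=-2\int_M\kappa\,\tau(\psi_l,v_i,v_j,v_r)\,dV_g+O(\lambda^{-4}).
\]
The product of the Gaussian envelopes of two distinct rays has integral $O(\lambda^{-2})$. We may thus replace the four waves by their leading terms in Lemma \ref{lem_beam}(b), with an error $O(\lambda^{-5/2})$.

In case (b), the product of the leading terms is exponentially small. In case (c), it is concentrated at $y$. There $\sum\Phi_j$ vanishes to second order, and the imaginary part of its Hessian is positive definite. Consequently, for $A$ bounded in $C^1$,
\begin{equation}\label{gauss}
\int_MA\prod_j\beta_j\,dV_g=\lambda^{-2}\big(c\,A(y)+O(\lambda^{-1/2})\big),\qquad c\ne0.
\end{equation}
The $l$th term of \eqref{survive} has $e_l$ in the $l$th slot of $\tau$ and $n_je_j$ in the other slots. The sum over $l$ is $(\mathcal C\tau)(n_1e_1,\dots,n_4e_4)$. The mean of $\rho(u')$ tends to one, and this proves (b) and (c).

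Let $m=5$. Expanding \eqref{rec}, we obtain two kinds of terms in \eqref{der}. In both, we transpose $G$ where necessary, so that each $G$ or $G^*$ acts on a pair.

The terms of the first kind contain $Q''$ three times. Each is the integral of two families $w$ from \eqref{pairs} against a bounded factor, and is $O(\lambda^{-6})$.

The terms of the second kind contain $Q''$ and $Q'''$ once each. There are ten of them, one for each choice of two among the five waves $\psi_l$ and $v_j$, $j\ne l$. They all have the same sign, and each has the form
\[
\int_M\pair{w,Q'''(\text{the other three waves})}\,dV_g,
\]
where $w$ is associated to the pair $F$ of the two chosen waves. Let these have the indices $i$ and $j$. The integrand is negligible away from $y$, and the second factor is $O(\lambda^{-1})$ in $L^2$. Near $y$, the pair $F$ is a Gaussian wave packet of frequency $\lambda(k_i+k_j)$, up to $O(\lambda^{-3/2})$ in $L^2$. So Lemma \ref{lem_wf}(b) gives
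\[
w=\frac{F}{2\lambda^2\pair{k_i,k_j}}+O(\lambda^{-7/2})\qquad\text{in $L^2$ near }y.
\]
We insert the leading terms of the five waves and use \eqref{Qder} and \eqref{gauss}. The sum in \eqref{survive} becomes
\[
\lambda^{-8s-8}\big(c\,\kappa(y)^2(\mathcal C\alpha_{\phi'(y)})(n_1e_1,\dots,n_5e_5)+O(\lambda^{-1/2})\big).
\]
The form $\alpha_b$ is linear in $b$. By dominated convergence, the mean of $\rho(u')H(u')\phi'(y)$ tends to $\E[H\phi(y)]$. This proves (d) and completes the proof of Proposition \ref{prop_corr}.\qed

\section{Inversion of the correlation data}\label{sec_inv}

\subsection{Two geometric lemmas}

The light rays of $M$ form a five-dimensional manifold, which we may identify with the unit sphere bundle of $\Sigma$. Along a ray of a smooth family $\gamma_\theta$, the quantity $\pair{\p_\theta\gamma_\theta,\dot\gamma_\theta}$ is constant in an affine parametrization. We call a two-parameter family a \emph{front} if it is immersed in the space of rays and this quantity vanishes. The rays through a point form a front.

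\begin{lemma}\label{lem_focus}
Let $\gamma$ be a light ray and let $I\subset[0,T]$ be closed. Suppose that every ray of a front meets $\gamma$ at a time in $I$. Then a non-empty open set of rays of the front passes through a single point of $\gamma$, with time in $I$.

In particular, for any $y\in M$, the rays through $y$ that meet $\gamma$ at a point other than $y$ form a nowhere dense set.
\end{lemma}

\begin{proof}
We parametrize the rays by $t$, and restrict $\theta$ to a closed disc on which $\gamma_\theta\ne\gamma$. At a meeting point the two velocities differ. By the implicit function theorem and compactness, the set of meeting pairs $(\theta,t)$ with $t\in I$ is covered by finitely many smooth local graphs $t=t(\theta)$. For one of these graphs, $t(\theta)\in I$ and
\[
\gamma_\theta(t(\theta))=\gamma(t(\theta))
\]
on an open set of $\theta$. We differentiate in $\theta$ and pair with $\dot\gamma_\theta$. This gives $\pair{\dot\gamma,\dot\gamma_\theta}\,\p_\theta t=0$. Non-parallel null vectors are not orthogonal, so $t(\theta)$ is locally constant.

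For the last claim, note that for small $\epsilon$, a ray through $y$ other than $\gamma$ cannot meet $\gamma$ when $0<|t-t(y)|<\epsilon$. The set in question is thus closed away from $\gamma$. If it had an interior point, the first claim with $I=\{|t-t(y)|\ge\epsilon\}$ would contradict (NR).
\end{proof}

For $y\in M^\circ$ and $m=4,5$, let $\mathcal Q_m(y)$ be the set of $m$-tuples of non-zero, pairwise non-parallel null covectors at $y$ whose sum is zero.

\begin{lemma}\label{lem_res}
\begin{itemize}
\item[(a)] For $i\ne j$, the projection of $\mathcal Q_m(y)$ to $(k_i,k_j)$ is an open map.
\item[(b)] The operator $\mathcal C$ is invertible on an open dense subset of $\mathcal Q_m(y)$.
\item[(c)] Any three distinct null directions lie on a circle of the celestial sphere. Any four distinct directions on a circle are the directions of an element of $\mathcal Q_4(y)$.
\item[(d)] Every non-empty open set of directions contains the directions of an element of $\mathcal Q_5(y)$ with $\sum_{i<j}\pair{k_i,k_j}^{-1}\ne0$.
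\end{itemize}
\end{lemma}

\begin{proof}
The tangent space of the null cone at $k$ is $k^\perp$. If $k$ and $k'$ are not parallel, then $k^\perp+k'^\perp=T_y^*M$. Hence addition of two null covectors is a submersion at $(k,k')$. A small change of $k_i$ and $k_j$ can therefore be compensated by changing two other entries. This proves (a).

Part (b) is a form of the classical theorem on collision invariants. The eigenvalues of $\mathcal C$ are the sums $\sum_j\theta_j(k_j)$, where $\theta_j(k)$ is an eigenvalue of $n(k)^{-1}$. The functions $\theta_j$ are non-zero, homogeneous of degree $2s+1$, and smooth on an open dense conic set. Suppose that one such sum vanishes on an open subset of $\mathcal Q_m(y)$. By (a), we may assume that the $\theta_j$ are smooth there. Varying $k_1$ and $k_2$ with their sum fixed, we get
\[
d\theta_1(k_1)\zeta=d\theta_2(k_2)\zeta,\qquad\zeta\in k_1^\perp\cap k_2^\perp.
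\]
By (a), this holds for an open set of $(k_1,k_2)$. Rescaling $k_1$ changes only the left-hand side, so both sides vanish. As $k_2$ varies, the planes $k_1^\perp\cap k_2^\perp$ span $k_1^\perp$, and this space contains $k_1$. Thus $d\theta_1(k_1)k_1=0$, contrary to Euler's identity.

For (c), three distinct null directions are linearly independent, and the null directions in their span form a circle. Four directions on it satisfy a linear relation, in which no coefficient can vanish.

For (d), take an element $(k,k_3,k_4,k_5)$ of $\mathcal Q_4(y)$ with directions in the open set. Replace $k$ by two non-parallel null covectors $k_1,k_2$ close to $k/2$, and adjust $k_3,k_4$ so that the sum is zero. As $k_1,k_2\to k/2$, the term $\pair{k_1,k_2}^{-1}$ tends to infinity and the others stay bounded.
\end{proof}

\subsection{The visible region}

Let $\mho\subset M^\circ$ be open. A \emph{sight line} $\sigma$ is a null direction at a point of $\mho$, and $\gamma_\sigma$ denotes its light ray. For $y\in M^\circ$, let $\S(y)$ be the set of sight lines whose rays pass through $y$ strictly before the base point of $\sigma$. The \emph{visible region} is the open set
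\[
\V(\mho)=\{y\in M^\circ:\S(y)\ne\emptyset\}\supset\mho.
\]
The pairs $(y,\sigma)$ with $\sigma\in\S(y)$ form a manifold, and its projection to $y$ is a submersion. The fibre $\S(y)$ has dimension three. Its local coordinates are the direction of the ray at $y$ and the position of the base point on the ray. Whenever we vary a direction at $y$, we vary the sight line smoothly with it.

\begin{proposition}\label{prop_vis}
If two systems agree on $\mho_1$ and $\mho_2$, then $(\Psi,\Omega,U)$ extends so that they agree on $\V(\mho_1)$ and $\V(\mho_2)$. Moreover, $\kappa_1=\kappa_2\circ\Psi$ there.
\end{proposition}

We prove this in the next three subsections. We identify $\mho_1$ with $\mho_2$, together with the bundles over them, and write $\gamma^1_\sigma$ and $\gamma^2_\sigma$ for the rays of $\sigma$ in the two space-times.

A conformal change supported in $M_2^\circ$ turns the second system into another system with the same Cauchy data. We use this freedom to assume that $\Omega=1$ near any given compact set on which $\Omega$ has been constructed. In particular, the same detectors can be used in both systems, and their readings have the same joint law. By Proposition \ref{prop_corr}(a), the two systems have the same $s$, and the same $n(k)$ over $\mho$.

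\subsection{Recovery of the conformal structure}

\emph{Step 1. If $\sigma_1,\sigma_2,\sigma_3\in\S_1(y)$, then the three rays $\gamma^2_{\sigma_j}$ have a common point.}

Let $\pi(\sigma)\in\Sigma_2$ be the initial point of $\gamma^2_\sigma$. We call $(y,\sigma)$ \emph{regular} if the differential of $\pi|_{\S_1(y)}$ at $\sigma$ is non-zero. Otherwise $T_\sigma\S_1(y)$ equals $\ker d\pi$, as both have dimension three. For a fixed $\sigma$, any two non-regular points $y$ are thus conjugate along $\gamma^1_\sigma$, and so such points are isolated. It follows that the regular pairs are open and dense.

Take an element of $\mathcal Q_4(y)$, together with regular sight lines in its directions. By Lemmas \ref{lem_focus} and \ref{lem_res}(a),(b), an arbitrarily small perturbation has the following properties:
\begin{itemize}
\item the rays in $M_1$ meet pairwise only at $y$;
\item the operator $\mathcal C$ of the first system is invertible;
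\item the rays in $M_2$ start from distinct points.
\end{itemize}
For the last property we used that $\pi$ is not constant on any open set of regular sight lines in $\S_1(y)$.

We place detectors on the perturbed sight lines. In the first system they collide at $y$, and for suitable polarizations the limit in Proposition \ref{prop_corr}(c) is non-zero. By Proposition \ref{prop_corr}(b) for the second system, the four rays in $M_2$ have a common point.

Having a common point is a closed condition, since $M_2$ is compact. By Lemma \ref{lem_res}(c), the claim follows for three regular sight lines with distinct directions. Now consider a general triple. For each $j$, the points near $y$ that have a regular sight line close to $\sigma_j$ form an open dense set. The triple is therefore a limit of regular triples at nearby points, and the claim follows.

\emph{Step 2. For $y\in\V(\mho_1)$, exactly one point $\Psi(y)\in M_2$ lies on $\gamma^2_\sigma$ for all $\sigma\in\S_1(y)$.}

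Let the direction at $y$ range over a small disc. The rays $\gamma^1_\sigma$ form a front. So do the rays $\gamma^2_\sigma$, because being a front can be checked in $\mho$. By Step 1, they all meet any given one of them. By Lemma \ref{lem_focus}, an open set of them passes through a point $y'$. They form an open set of rays through $y'$. By the same lemma, two of them meet only at $y'$. Step 1, applied to these two and an arbitrary third, shows that $y'\in\gamma^2_\sigma$ for all $\sigma\in\S_1(y)$. Uniqueness follows from (NR).

\emph{Step 3. The map $\Psi$ is a conformal diffeomorphism onto $\V(\mho_2)$.}

Sight lines whose segments stay in $\mho$ show that $\Psi$ is the identity on $\mho$. If $y_j\to y$, then each element of $\S_1(y)$ is a limit of elements of $\S_1(y_j)$. So every limit point of $\Psi(y_j)$ is $\Psi(y)$, and $\Psi$ is continuous.

Fix $\sigma$, with base point $z$, and consider the open segment of $\gamma^1_\sigma$ between $\Sigma_1$ and $z$. It is mapped into $\gamma^2_\sigma$. Suppose that two of its points $y_1,y_2$ have the same image $y'$. Near $\sigma$, both $\S_1(y_1)$ and $\S_1(y_2)$ then coincide with the three-dimensional manifold of sight lines whose rays in $M_2$ pass through $y'$. By (NR), $y_1=y_2$.

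Thus $\Psi$ is strictly monotone on the segment, and it is the identity near $z$. The image therefore lies strictly between $\Sigma_2$ and $z$. This shows that $\Psi(y)\in\V(\mho_2)$ and $\S_1(y)\subset\S_2(\Psi(y))$. Interchanging the systems gives a map in the other direction, which is the inverse of $\Psi$ by (NR).

Near a given point, choose two sight lines of $y$ that depend smoothly on $y$ and have distinct rays in $M_2$. These rays meet at $\Psi(y)$ with different velocities. As $\Psi$ is continuous, the implicit function theorem shows that it is smooth. The same holds for its inverse.

Finally, $d\Psi$ maps an open part of the null cone of $g_1$ into the null cone of $g_2$, and preserves its time orientation. A quadratic form that vanishes on an open part of the null cone of $g_1$ is a multiple of $g_1$. Hence $\Psi^*g_2=\Omega^2g_1$. From now on we identify the two visible regions by $\Psi$.

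\subsection{Recovery of the bundle and the connection}\label{sec_conn}

Let $\sigma\in\S(y)$ have the base point $z$. The segment from $y$ to $z$ lies in the visible region. Let $U(\sigma):E_{1,y}\to E_{2,y}$ be the parallel transport from $y$ to $z$ for $\nabla_1$, followed by the parallel transport back to $y$ for $\nabla_2$. This is an isometry. It intertwines the matrices $n(k)$ of the two systems for $k$ in the direction of $\sigma$, since they agree at $z$.

By Lemmas \ref{lem_focus} and \ref{lem_res}, a dense set of elements of $\mathcal Q_4(y)$ with visible directions gives detectors that collide at $y$ in both systems, with $\mathcal C$ invertible. After a conformal change, the two metrics agree near the four segments. The constant $c$ in Proposition \ref{prop_corr}(c) is then the same for both systems. We compare the two limits and invert $\mathcal C$ and the $n_j$. This gives
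\begin{equation}\label{tau}
\kappa_1(y)\,\tau(a_1,\dots,a_4)=\kappa_2(y)\,\tau\big(U(\sigma_1)a_1,\dots,U(\sigma_4)a_4\big).
\end{equation}
By continuity, \eqref{tau} holds whenever $\sigma_1,\dots,\sigma_4\in\S(y)$ have distinct directions on a circle.

On real unit vectors $|\tau|\le3$, with equality exactly when all four are parallel. Taking the maximum in \eqref{tau} gives $\kappa_1(y)=\kappa_2(y)$. Taking all the $a_j$ equal then gives
\[
U(\sigma_j)=\epsilon_jU(\sigma_1),\qquad\epsilon_j=\pm1,\qquad\epsilon_2\epsilon_3\epsilon_4=1.
\]
Let $\sigma_1$ and $\sigma_4$ have different directions. Choose $\sigma_2$ and $\sigma_3$ close to $\sigma_1$, with directions on a circle through those two. By continuity $\epsilon_2=\epsilon_3=1$, and so $U(\sigma_4)=U(\sigma_1)$.

It follows that $U(\sigma)$ depends only on $y$. It defines a smooth bundle isometry $U$, which is the identity over $\mho$. By construction, $U$ is parallel in every visible direction. These directions span $T_yM$, so $U^*\nabla_2=\nabla_1$. In the Hermitian case parallel transport is complex linear, and so is $U$. From now on we identify the bundles by $U$ and write $\phi_2$ in place of $\Omega\phi_2$.

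\subsection{Recovery of the law of the field}

Let $H_0$ be a polynomial in finitely many integrals of $\phi$ against test sections supported in $\mho$. Let $y_1,\dots,y_r$ be visible points, let $b_i\in E_{y_i}$, and put
\[
H=H_0\prod_{i=1}^r\pair{\phi(y_i),b_i}.
\]
We show by induction on $r$ that $\E[H]$ is the same for both systems, for all such $H$. For $r=0$ this is the hypothesis. Suppose that it holds for some $r$, and fix $H$.

A ray meets its own mirror ray at finitely many points. Hence a dense set of visible points $y$ has a sight line $\sigma$ whose mirror ray misses $y$ in both space-times. The same is then true of all nearby sight lines of $y$.

Fix such a $y$. By Lemma \ref{lem_res}(d), there is a non-empty open subset of $\mathcal Q_5(y)$, with directions near that of $\sigma$, on which
\[
\Theta:=\sum_{i<j}\pair{k_i,k_j}^{-1}\ne0.
\]
We apply Lemma \ref{lem_focus}, with $\gamma$ a ray through $y$ or a mirror ray, together with Lemma \ref{lem_res}(a),(b). They give an element of this subset for which $\mathcal C$ is invertible and the hypotheses of Proposition \ref{prop_corr}(d) hold in both systems.

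For each $\lambda$, the induction hypothesis applies with $H_0$ replaced by $H_0X_1\cdots X_5$. Thus $\E[HX_1\cdots X_5]$ is the same for both systems. Let $\lambda\to\infty$. As $\kappa_1=\kappa_2\ne0$, Proposition \ref{prop_corr}(d) gives
\[
\alpha_b=0,\qquad b=\E[H\phi_1(y)]-\E[H\phi_2(y)].
\]
For a real unit vector $a$, formula \eqref{alpha} gives $\alpha_b(a,\dots,a)=9\,\Theta\pair{b,a}$. Hence $b=0$. By continuity this holds at every visible $y$, which completes the induction.

All the joint moments of the values of $\phi_1$ and $\phi_2$ in the visible region therefore agree. These values are bounded, so the laws agree. This completes the proof of Proposition \ref{prop_vis}.\qed

\subsection{From the visible region to the causal past}

\begin{proof}[Proof of Theorem \ref{main}]
We apply Proposition \ref{prop_vis} to $\mho_j$, and then again to $\V(\mho_j)$. It follows that the systems agree on the sets $\V(\V(\mho_j))$, and that $\kappa_1=\kappa_2$ there. We claim that
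\[
\V(\V(\mho))=\mathbb P(\mho).
\]
The causal past of an open set equals its chronological past, and this gives one inclusion. Conversely, let $y\in I^-(z)$ with $z\in\mho$ and $t(y)>0$. Follow any light ray from $y$ to the future. It reaches $t=T$, so it meets the boundary of the causal past of $z$ at a point $y'\ne y$. By global hyperbolicity, either $y'=z$ or a light ray runs from $y'$ to $z$. Hence $y'\in\V(\mho)$, and $y\in\V(\V(\mho))$.

It remains to compare the potentials. The operator $\Omega^3P_2\Omega^{-1}$ has the form $\Box_{\nabla_1}+\tilde q$, with the metric $g_1$. Since the laws agree on $\mathbb P(\mho_1)$, the field $\phi_1$ solves \eqref{eq} there with both $q_1$ and $\tilde q$. So for each $y\in\mathbb P(\mho_1)$,
\[
(q_1(y)-\tilde q(y))\,\phi_1(y)=0\qquad\text{almost surely}.
\]
The measure $\mathbb G$ has full support in $\H^{m_0}$, so the support of \eqref{law} contains an open set. The map $u\mapsto\phi_1(y)$ is a submersion, because the linearized equation can be solved backwards from $y$ with any prescribed value there. The support of the law of $\phi_1(y)$ therefore contains an open subset of $E_y$, and $q_1(y)=\tilde q(y)$.
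\end{proof}

\end{document}
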